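\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Linear chemical distance in supercritical percolation\\ on graphs of intermediate growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
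\maketitle

\begin{abstract}
In supercritical percolation on $\Z^d$, the distance between two vertices inside their cluster is at most a constant times their graph distance, apart from an exponentially small probability. The known extensions of this theorem of Antal and Pisztora need either polynomial growth, or a finite presentation and $p$ close to $1$. Here we prove it for every $p>p_c$ on every transitive graph whose balls have volume at most $\exp(r^\beta)$ for some $\beta<1$. This includes the first Grigorchuk group, and for these graphs it answers questions of Tim\'ar and of Gorski and Procaccia. We also prove the linear bound, with a stretched exponential tail, on all transitive graphs with F\o lner function at most $\exp(n^K)$, such as lamplighter groups over $\Z^d$. It follows that the infinite cluster of the Grigorchuk group has the growth of the group, and that first passage times on all these graphs are at most linear without any moment assumption. The main step is to rule out bottlenecks by adding a few random edges and counting the long cycles that they create.
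\end{abstract}

\section{Introduction}

\subsection{Motivation and background}

Let $G=(V,E)$ be an infinite, connected, locally finite, vertex-transitive graph, with graph distance $d$. In Bernoulli percolation, each edge is open with probability $p$, independently of the others. The graph distance $d_\omega$ in the open subgraph $\omega$ is called the \emph{chemical distance}. Above the critical point $p_c$, one expects an infinite cluster to resemble $G$ on large scales. For $G=\Z^d$, Antal and Pisztora \cite{AP96} made this precise for distances: for every $p>p_c$ there are $c,C>0$ such that
\begin{equation}\label{e.AP}
\P_p\big(t\le d_\omega(x,y)<\infty\big)\le e^{-ct}\qquad\text{for all } x\neq y \text{ and } t\ge C\,d(x,y).
\end{equation}
This estimate is a basic input for shape theorems and for the study of random walks on clusters. It is also relevant to spreading processes with heavy-tailed passage times, since it says that very slow edges can be avoided at a bounded cost per step.

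Much less is known in the general setting of Benjamini and Schramm \cite{BS96}. Tim\'ar \cite[Question 2.7]{Tim06} asked whether, on a transitive graph, the chemical distance between two neighbours in the same cluster has an exponential tail. Gorski and Procaccia \cite{GP25} proved \eqref{e.AP} for all $p>p_c$ on transitive graphs of \emph{polynomial growth}, building on the local uniqueness theorem of Contreras, Martineau and Tassion \cite{CMT24}. They also proved it on Cayley graphs of \emph{finitely presented} groups for $p$ close to $1$, and they suggested that such a theorem might hold throughout the uniqueness phase of any quasi-transitive graph. For amenable graphs, this phase contains all $p>p_c$ \cite{BK89,LP16}.

All these proofs get around an obstacle by walking along its boundary. This works because every cycle of the graph is a sum of cycles of bounded diameter. That property fails for the first Grigorchuk group and for lamplighter groups, which are not finitely presented. As far as we know, no linear bound on the chemical distance was known for them at any $p<1$.

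Recently, Diskin, Easo, Radhakrishnan, Sudakov and Tassion \cite{DERST26} proved \emph{supercritical sharpness} on all transitive graphs: large finite clusters are as unlikely as the isoperimetry of $G$ allows. Their theorem is our main probabilistic input. By itself, it does not say that two large pieces of the infinite cluster lying side by side are joined by a short path. Indeed, it also applies to graphs with infinitely many infinite clusters.

\subsection{Results and outline}

Write $\vol(r)$ for the number of vertices in a ball of radius $r$. Our first result is the Antal--Pisztora theorem, in its original form, for graphs of at most stretched exponential growth.

\begin{theorem}\label{t.main}
Let $G$ be a transitive graph such that, for some $\beta<1$,
\begin{equation}\label{e.G}\tag{G}
\vol(r)\le \exp(r^\beta)\qquad\text{for all large } r.
\end{equation}
Then for every $p>p_c$ there are $c,C>0$ such that \eqref{e.AP} holds.
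\end{theorem}

Most of the proof uses only that $G$ has F\o lner sets of moderate size. Let $\partial\Lambda$ denote the edge boundary of $\Lambda\subset V$. The condition is that there is an integer $K\ge 1$ such that, for every integer $n\ge2$, some finite nonempty $\Lambda\subset V$ satisfies
\begin{equation}\label{e.F}\tag{F}
|\partial\Lambda|\le |\Lambda|/n\qquad\text{and}\qquad \log|\Lambda|\le n^K .
\end{equation}
This follows from \eqref{e.G}, and it also holds for many graphs of exponential growth; see Section~\ref{s.examples}.

\begin{theorem}\label{t.folner}
Let $G$ be a transitive graph satisfying \eqref{e.F}. There is $\gamma>0$, depending only on $K$, such that for every $p>p_c$ there is $C<\infty$ with
$$
\P_p\big(t\le d_\omega(x,y)<\infty\big)\le \exp(-t^\gamma)\qquad\text{for all } x\ne y\text{ and } t\ge C\,d(x,y).
$$
\end{theorem}

We give two applications. Hutchcroft \cite{Hut22} proved that exponential growth is inherited by supercritical infinite clusters. Under \eqref{e.G}, the growth function itself is inherited. Here $o$ is a fixed vertex, and $B_\omega(o,r)$ is the ball in the chemical distance.

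\begin{corollary}\label{c.growth}
Assume \eqref{e.G} and let $p>p_c$. There is $c>0$ such that, almost surely on the event $\{o\leftrightarrow\infty\}$,
$$c\vol(cr)\le |B_\omega(o,r)|\le \vol(r)\qquad\text{for all large } r.$$
\end{corollary}

The second application extends the upper bound in a theorem of Cox and Durrett \cite{CD81}. Give the edges i.i.d.\ passage times in $[0,\infty)$, and let $T(x,y)$ be the infimum of the total passage times of paths from $x$ to $y$.

\begin{corollary}\label{c.fpp}
Assume \eqref{e.F} and $p_c<1$. For every passage time distribution there is $C<\infty$ such that $\P\big(T(x,y)>C\,d(x,y)\big)\to0$ as $d(x,y)\to\infty$.
\end{corollary}

On a tree, this fails for every distribution with infinite mean, because every edge is a bottleneck. Our proof is a quantitative way of saying that the graphs above have no bottlenecks, even after percolation.

In Section~\ref{s.paths} we show that any two sets of size $k$ in a ball of radius $n$ are very likely to be joined by $k/n^{O(1)}$ edge-disjoint open paths of length $n^{O(1)}$. If they were not, then a sparse set of edges would block the short connections between many translates of the two sets. A few extra random edges would then often close only long cycles. However, a graph without short cycles on a small F\o lner set is almost a forest, so there is no room for these edges.

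When the growth is superpolynomial, $k$ can be any power of $n$, and the polynomial losses become harmless. In Section~\ref{s.unique} we deduce a strong form of local uniqueness. In Section~\ref{s.folner} we apply it at all scales along a geodesic of $G$, which proves Theorem~\ref{t.folner}. Section~\ref{s.exp} gives the exponential bound near the two endpoints that is needed for Theorem~\ref{t.main}.

\subsection{Extensions and open questions}

We do not settle the questions of \cite{Tim06,GP25} for all transitive graphs. In particular, we do not know whether \eqref{e.AP} holds under subexponential growth alone. Our argument needs the F\o lner sets in \eqref{e.F} to have polynomial logarithmic size.

Can the tail in Theorem~\ref{t.folner} be made exponential? Between vertices whose chemical balls grow quickly, it is already exponential under \eqref{e.F}; see Proposition~\ref{p.bulk}. What is missing is Lemma~\ref{l.end} for graphs of exponential growth. Its proof compares the cost of a long thin piece of cluster with the number of places where the piece could be, and this is where \eqref{e.G} is needed.

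\subsection{Notation}

The degree of $G$ is $\Delta$, and $B(x,r)$ is the ball in the metric $d$. An edge \emph{touches} a set of vertices if it has an endpoint in that set. We identify a configuration $\omega$ with its set of open edges, and put $\partial_\omega S=\partial S\cap\omega$. The cluster of $x$ is $\CC_x$, and $\theta(p)=\P_p(o\leftrightarrow\infty)$. In the standard coupling, the edges have i.i.d.\ uniform labels in $[0,1]$, and $\omega_p$ is the set of edges with label at most $p$. Constants $c,C$, and the meaning of ``large'', may depend on $G$ and on the percolation parameters. The constants may change from line to line.

\section{Two basic examples}\label{s.examples}

\subsection{Groups of intermediate growth}

The first Grigorchuk group has superpolynomial growth \cite{Gri84} and satisfies \eqref{e.G} with $\beta=0.77$ \cite{Bar98}. Its Cayley graphs have $p_c<1$ \cite{MP01}. So Theorem~\ref{t.main} applies to all of them, on a nontrivial interval of parameters.

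\begin{lemma}
Condition \eqref{e.G} implies condition \eqref{e.F}.
\end{lemma}

\begin{proof}
We have $|\partial B(o,j)|\le\Delta(\vol(j+1)-\vol(j))$. If $|\partial B(o,j)|>\vol(j)/n$ for all $j<R$, then $\vol(R)\ge(1+1/(\Delta n))^R\ge\exp(R/(2\Delta n))$. This contradicts \eqref{e.G} for $R=\lceil Cn^{1/(1-\beta)}\rceil$ with $C$ large. Hence one of these balls has the required boundary, and the logarithm of its size is at most $R^\beta$.
\end{proof}

\subsection{Lamplighter groups}

Consider $\Z_2\wr\Z^d$, where a generator either moves the lamplighter one step or switches the lamp at its position. Let $\Lambda$ be the set of elements for which the lamplighter and all the lit lamps lie in $\{1,\dots,m\}^d$. Then $|\Lambda|=m^d2^{m^d}$ and $|\partial\Lambda|=2d|\Lambda|/m$. Taking $m=2dn$ gives \eqref{e.F}. These groups have exponential growth, and already for $d=1$ their minimal cutsets are not coarsely connected \cite{Tim07}.

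\section{Many short disjoint paths}\label{s.paths}

\subsection{Preliminaries}

Both theorems are trivial for $p=1$, and for graphs of polynomial growth they follow from \cite[Theorem 1]{GP25}, which states \eqref{e.AP}. Except in the proofs of the two corollaries, \emph{we assume from now on that $G$ satisfies \eqref{e.F}, that it does not have polynomial growth, and that $p_c<p<1$.} We will use the following known results.

\medskip\noindent\textbf{Growth and isoperimetry.} Tessera and Tointon \cite[Theorem 1.3]{TT21} proved that a transitive graph with $\liminf_{r\to\infty}\vol(3r)/\vol(r)<\infty$ is quasi-isometric to a virtually nilpotent group, and hence has polynomial growth. Thus $\vol(3r)/\vol(r)\to\infty$ for our graph. In particular, for every $a>0$ and all large $r$,
\begin{equation}\label{e.growth}
\vol(r)\ge r^a\qquad\text{and}\qquad \vol(r^2)\ge r^a\vol(2r).
\end{equation}
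By \eqref{e.F}, the graph is amenable, so its automorphism group is unimodular \cite{SW90}. On a unimodular transitive graph, every finite set $S$ satisfies $|\partial S|\ge |S|/(2R)$, where $R$ is the least radius with $\vol(R)\ge2|S|$; see \cite{SC95,LP16}. Hence
\begin{equation}\label{e.iso}
\Phi(n):=\min\{|\partial S| : n\le|S|<\infty\}\ge n^{1-o(1)}.
\end{equation}

\noindent\textbf{Supercritical sharpness.} By \cite[Theorems 1 and 2]{DERST26}, on any transitive graph and for any $p>p_c$, there is $c>0$ such that, for all $n\ge1$ and all finite $S\subset V$,
\begin{gather}
\P_p(n\le|\CC_o|<\infty)\le e^{-c\Phi(n)},\qquad \P_p(S\not\leftrightarrow\infty)\le e^{-c\Phi(|S|)},\label{e.sharp}\\
\P_p\big(|\CC_o|<\infty,\ \CC_o\not\subset B(o,n)\big)\le e^{-cn}.\label{e.radius}
\end{gather}

\noindent\textbf{Talagrand's inequality} \cite[Theorem 4.1.1]{Tal95}. Let $\cA,\cB$ be events depending on finitely many edges. Suppose that for each $\omega\in\cB$ there are weights $\alpha_e\ge0$, with $0<\|\alpha\|_2<\infty$, such that $\sum_{e:\,\omega_e\ne\omega'_e}\alpha_e\ge u\|\alpha\|_2$ for all $\omega'\in\cA$, where $u\ge 0$. Then
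\begin{equation}\label{e.tal}
\P_p(\cA)\,\P_p(\cB)\le e^{-u^2/4}.
\end{equation}

\noindent\textbf{The Moore bound} \cite{AHL02}. A graph on $w$ vertices with no cycle of length at most $2\ell$ has at most $w(1+w^{1/\ell})/2$ edges. If $\log w\le\ell$, this is at most
\begin{equation}\label{e.moore}
w+\frac{w\log w}{\ell}.
\end{equation}

We also need a way to place a fixed pattern at a random position in a F\o lner set.

\begin{lemma}\label{l.place}
For every finite nonempty $\Lambda\subset V$ there is a random automorphism $\varphi$ of $G$ with the following properties. For all $u,v\in V$, we have $\P(\varphi(u)=v)\le1/|\Lambda|$. For every path $\rho$ of length at most $j$ starting at $o$, we have $\P(\varphi(\rho)\not\subset\Lambda)\le j|\partial\Lambda|/|\Lambda|$.
\end{lemma}

\begin{proof}
By unimodularity, the sets $\{\varphi:\varphi(u)=v\}$ all have the same Haar measure. Sample $\varphi$ from the normalized restriction of Haar measure to $\{\varphi:\varphi(o)\in\Lambda\}$. This gives the first bound. If $\varphi(\rho)$ leaves $\Lambda$, then one of its first $j$ vertices is the inner endpoint of an edge of $\partial\Lambda$, which gives the second bound.
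\end{proof}

\subsection{Paths in the graph}

The next lemma combines two familiar ideas: extracting a weak expander by an extremal choice, as in \cite{KS96}, and greedy routing in expanders, as in \cite{KR96}.

\begin{lemma}\label{l.ambient}
Let $n$ be large, and put $\lambda=n^{3K+3}$. If $S,S'\subset B(o,n)$ are disjoint and $|S|=|S'|=k\ge 1$, then $G$ contains at least $k/\lambda$ edge-disjoint paths from $S$ to $S'$ of length at most $\lambda$.
\end{lemma}

\begin{proof}
Put $\eps=1/(8n)$ and $T=(8n)^K$, and let $\Lambda_0$ be given by \eqref{e.F} with parameter $8n$. Among its nonempty subsets, let $\Lambda$ minimize
$$f(\Lambda)=\frac{|\partial\Lambda|}{|\Lambda|}+\frac{\eps}{T}\log|\Lambda|.$$
Then $|\partial\Lambda|/|\Lambda|\le f(\Lambda_0)\le1/(4n)$. By Lemma~\ref{l.place}, some automorphism maps all but at most $k/2$ vertices of $S\cup S'$ into $\Lambda$. After moving $\Lambda_0$ and $\Lambda$ by its inverse, we may assume that $\Lambda$ contains at least $k/2$ vertices of each of $S$ and $S'$.

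Split $\Lambda$ into nonempty sets $W,W'$ with $|W|\le|\Lambda|/2$, and let $e(W,W')$ be the number of edges between them. Since $f(W),f(W')\ge f(\Lambda)$,
$$
2e(W,W')=|\partial W|+|\partial W'|-|\partial\Lambda|\ge\frac{\eps}{T}\Big(|W|\log\frac{|\Lambda|}{|W|}+|W'|\log\frac{|\Lambda|}{|W'|}\Big).
$$
Hence $e(W,W')\ge h|W|$, where $h=\eps/(4T)$.

Delete any set of at most $hk/4$ edges from the graph induced on $\Lambda$. Every $W$ with $k/2\le|W|\le|\Lambda|/2$ still has at least $h|W|/2$ edges to $\Lambda\setminus W$. So the successive neighbourhoods of $S\cap\Lambda$ in the remaining graph grow by a factor of at least $1+h/(2\Delta)$, until they contain more than half of $\Lambda$. The same holds for $S'\cap\Lambda$. As $\log|\Lambda|\le T$, there remains a path from $S$ to $S'$ of length at most $\lambda_0=2\lceil4\Delta T/h\rceil$. Choosing such paths one after another and deleting their edges, we find at least $hk/(4\lambda_0)$ of them. Finally, $4\lambda_0/h=O(n^{3K+2})$.
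\end{proof}

\subsection{Paths in percolation}

The following proposition is the heart of the paper. It is important that $\kappa$ does not depend on $k$. The count of long cycles in its proof is the one behind the greedy spanner of \cite{ADDJS93}, and the boundary term is handled as in the Burton--Keane argument \cite{BK89}.

\begin{proposition}\label{p.link}
There is an integer $\kappa\ge1$, depending only on $K$, such that the following holds for every $p\in(p_c,1)$ and all large $n$. Let $k\ge n^\kappa$ be an integer, and let $S,S'\subset B(o,n)$ be disjoint sets of size at least $k$. Then, with probability at least $1-C\exp(-k/n^\kappa)$, there are at least $k/n^\kappa$ edge-disjoint open paths from $S$ to $S'$ of length at most $n^\kappa$.
\end{proposition}

\begin{proof}
We may assume that $|S|=|S'|=k$. Let $\rho_1,\dots,\rho_m$ be paths given by Lemma~\ref{l.ambient}, where $m=\lceil k/\lambda\rceil$. Fix $q\in(p_c,p)$, and put $\theta=\theta(q)$ and $\delta=(p-q)/(1-q)$. Define
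\begin{gather*}
r=\lceil(\log n)^{1/3}\rceil,\qquad N=\Delta\vol(r),\qquad \nu=(\delta/N)^{2r+1},\\
\ell=(n\lambda^2)^{K+1},\qquad D=2\ell(2r+1),\qquad L=\lambda D,\qquad M=\lfloor m/(nL)\rfloor .
\end{gather*}
Since $\log N=O(r)$, both $N$ and $1/\nu$ are $n^{o(1)}$. Choose $\kappa$ so that $n^\kappa\ge32n\lambda L^2$ for large $n$. Then
\begin{equation}\label{e.M}
M\ge \frac{k}{2n\lambda L}\ge 16L\,\frac{k}{n^\kappa}.
\end{equation}
Let $X$ be the maximal number of edge-disjoint open paths from $S$ to $S'$ of length at most $L$. It is enough to prove that
\begin{equation}\label{e.goal}
\P_p(X\ge M)\ge\theta^2/4.
\end{equation}
Indeed, apply \eqref{e.tal} with $\cB=\{X\ge M\}$ and $\cA=\{X\le M/2\}$, taking $\alpha$ to be the indicator of the edges of $M$ such paths. We have $\|\alpha\|_2^2\le ML$, and any $\omega'\in\cA$ has a closed edge on at least $M/2$ of the paths. Hence \eqref{e.goal} gives $\P_p(X\le M/2)\le4\theta^{-2}\exp(-M/(16L))$, and \eqref{e.M} finishes the proof.

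Suppose, for a contradiction, that \eqref{e.goal} fails.

\medskip\noindent\textbf{Packing copies.} Let $\Lambda$ be given by \eqref{e.F} with parameter $n\lambda^2$. A \emph{copy} is an automorphism $\varphi$ together with a choice of $\lceil m/2\rceil$ of the paths $\varphi(\rho_i)$, all contained in $\Lambda$. Take a maximal family of copies whose chosen paths are all pairwise edge-disjoint. Let $J$ be the total number of chosen paths. We claim that
\begin{equation}\label{e.J}
J\ge\frac{|\Lambda|}{16\lambda^2}.
\end{equation}
Suppose not, and let $\varphi$ be as in Lemma~\ref{l.place}. For each $i$, the path $\varphi(\rho_i)$ shares a vertex with a chosen path with probability at most $(\lambda+1)^2J/|\Lambda|\le1/4$. It leaves $\Lambda$ with probability at most $(n+\lambda)/(n\lambda^2)\le1/4$. So for some $\varphi$ at least half of these paths do neither, contradicting maximality. The family of copies is deterministic, and we keep it fixed.

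\medskip\noindent\textbf{Adding extra edges.} Sample $\omega_q$, and let $\CC_\infty$ be the set of vertices in its infinite clusters. Call $u$ \emph{covered} if $d(u,\CC_\infty)\le r$. In that case, choose a nearest vertex $u^*\in\CC_\infty$ and a geodesic of $G$ from $u$ to $u^*$. By \eqref{e.growth}, \eqref{e.iso} and \eqref{e.sharp},
\begin{equation}\label{e.hole}
\P(u\text{ is not covered})\le\exp(-r^4)=o(1/\lambda).
\end{equation}
Let $E^*$ be the set of edges with both endpoints covered and in $\Lambda$. For $e=uv\in E^*$, let $\pi_e$ be the walk from $u^*$ to $v^*$ formed by $e$ and the two geodesics. It has length at most $2r+1$, and any given edge of $G$ lies on at most $N$ of these walks. Take independent uniform times $\tau_e\in[0,1]$, and put
$$\xi_t=\omega_q\cup\bigcup_{e\in E^*:\ \tau_e\le t}\pi_e,\qquad 0\le t\le\nu.$$

The law of $\xi_\nu$ is stochastically dominated by $\P_p$. To see this, condition on $\omega_q$. Realize $\{\tau_e\le\nu\}$ as the event that $2r+1$ independent coins, each with success probability $\delta/N$, all succeed. Assign a different one of these coins to each edge of $\pi_e$. An edge of $G$ receives at most $N$ coins in total, and it is added only if one of them succeeds. So the added edges are dominated by an independent percolation with parameter $\delta$, and $q+(1-q)\delta=p$.

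As time runs, each copy $\varphi$ collects edge-disjoint paths of $\xi_t$ from $\varphi(S)$ to $\varphi(S')$, of length at most $L$. At time $0$ and after each change of $\xi_t$, it adds paths according to a fixed rule, until it has $M$ of them or no further path can be added. Paths are never discarded, and different copies may use the same edges. Let $Z_t$ be the set of all edges on the paths collected by time $t$. There are at most $2J/m$ copies, so
\begin{equation}\label{e.Z}
|Z_t|\le\frac{2J}{m}\,ML\le\frac{2J}{n}.
\end{equation}
Call a copy \emph{full} if it has $M$ paths at time $\nu$. By the domination and the failure of \eqref{e.goal}, each copy is full with probability at most $\theta^2/4$.

Say that $e=uv\in E^*$ is \emph{defective} at time $t$ if there is no path of length at most $D$ from $u^*$ to $v^*$ in $\xi_t\setminus Z_t$. Say that $e$ is \emph{essential} if $\tau_e\le\nu$ and $e$ is defective just before time $\tau_e$. We estimate the number $Y$ of essential edges in two ways.

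\medskip\noindent\textbf{Lower bound.} Call one of the $J$ chosen paths \emph{usable} if its copy is not full, both its endpoints are in $\CC_\infty$, and all its vertices are covered. By the Harris inequality and \eqref{e.hole}, this has probability at least $\theta^2-\theta^2/4-o(1)\ge\theta^2/2$.

At every time $t\le\nu$, each usable path contains a defective edge. Otherwise, concatenating the detours for its edges would give a path in $\xi_t\setminus Z_t$ from $\varphi(S)$ to $\varphi(S')$ of length at most $\lambda D=L$, and its copy $\varphi$ could have added that path. The chosen paths are edge-disjoint, so the expected number of defective edges at time $t$ is at least $\theta^2J/2$.

If $e$ is defective at time $t$ and $\tau_e\le t$, then $\pi_e$ has an edge in $Z_t$. By \eqref{e.Z}, there are at most $2NJ/n$ such $e$. Whether an edge is defective at time $t$ is determined by $\omega_q$ and the history up to time $t$. Given this information, each clock with $\tau_e>t$ rings at rate $1/(1-t)\ge1$. Therefore
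\begin{equation}\label{e.lower}
\E Y\ge\int_0^\nu\E\big|\{e\text{ defective at time }t,\ \tau_e>t\}\big|\,dt\ge\nu\Big(\frac{\theta^2}{2}-\frac{2N}{n}\Big)J.
\end{equation}

\noindent\textbf{Upper bound.} Let $W$ be the set of vertices of $\CC_\infty$ within distance $r$ of $\Lambda$. Then $|W\setminus\Lambda|\le N|\partial\Lambda|$ and $|W|\le2|\Lambda|$. Every component of the graph induced by $\omega_q$ on $W$ has a vertex outside $\Lambda$, because it is connected to infinity. So a maximal spanning forest of this graph has at least $|W|-N|\partial\Lambda|$ edges.

To this forest, add a new edge $u^*v^*$ for every essential edge $e=uv$. Then delete the forest edges that lie in $Z_\nu$, and the new edges for which $\pi_e$ has an edge in $Z_\nu$. At most $(N+1)|Z_\nu|$ edges are deleted.

The resulting multigraph has no cycle of length at most $2\ell$. Indeed, such a cycle would contain a new edge; take the one with the largest time $\tau_e$. Replace each other new edge of the cycle by its walk. The rest of the cycle then becomes a walk from $u^*$ to $v^*$, of length at most $D$, that avoids $Z_\nu$ and is present before time $\tau_e$. This is impossible, since $e$ is essential.

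We have $\log|W|\le 2(n\lambda^2)^K\le\ell$, so \eqref{e.moore} applies. Together with \eqref{e.J} and \eqref{e.Z}, it gives
$$
Y\le N|\partial\Lambda|+(N+1)|Z_\nu|+\frac{4|\Lambda|}{n\lambda^2}\le\frac{100N}{n}\,J .
$$
Since $N/\nu=n^{o(1)}$, this contradicts \eqref{e.lower} for large $n$, and proves \eqref{e.goal}.
\end{proof}

\section{Local uniqueness}\label{s.unique}

\subsection{Pockets and fat vertices}

For $\eta\in(0,1)$, a finite set $P\subset V$ is an \emph{$\eta$-pocket} of $\omega$ if the graph induced by $\omega$ on $P$ is connected and $|\partial_\omega P|\le|P|^{1-\eta}$. We bound the probability of a large pocket by closing its boundary, a standard step in proofs of anchored isoperimetry; see, e.g., \cite{Pete08}.

\begin{lemma}\label{l.pocket}
Fix $\eta,\gamma\in(0,1)$. For all large $a$, the probability that $o$ belongs to an $\eta$-pocket of size at least $a$ is at most $\exp(-a^\gamma)$.
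\end{lemma}

\begin{proof}
Let $P\ni o$ have size $b$, and let $F\subset\partial P$. The probability that $P$ is connected by its own open edges and that $\partial_\omega P=F$ equals $(p/(1-p))^{|F|}\,\P_p(\CC_o=P)$. Sum over the sets $F$ with $|F|\le b^{1-\eta}$, and then over $P$. By \eqref{e.sharp}, the result is at most
$$\Big(\frac{\Delta b+1}{1-p}\Big)^{b^{1-\eta}}e^{-c\Phi(b)}.$$
Now use \eqref{e.iso} and sum over $b\ge a$.
\end{proof}

For the rest of the paper, put
$$A=20\kappa,\qquad\eta=\frac1{2A},\qquad L_n=n^{4\kappa},$$
and let the scales $n$ be powers of $2$. A vertex $z$ is \emph{$n$-fat} if $|B_\omega(z,n)|\ge n^A$. This depends only on the edges inside $B(z,n)$.

\begin{lemma}\label{l.fat}
Let $n$ be large. If $z$ is not $n$-fat, then $B_\omega(z,j)$ is an $\eta$-pocket for some $j$ with $n/2\le j<n$.
\end{lemma}

\begin{proof}
Put $b_j=|B_\omega(z,j)|$. If $B_\omega(z,j)$ is not an $\eta$-pocket, then $b_{j+1}\ge b_j+b_j^{1-\eta}/\Delta$. Since $(1+x)^\eta\ge1+(2^\eta-1)x$ on $[0,1]$, it follows that $b_{j+1}^\eta\ge b_j^\eta+(2^\eta-1)/\Delta$. If this holds for all $j\in[n/2,n)$, then $b_n\ge(cn)^{2A}\ge n^A$.
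\end{proof}

Note that $|B_\omega(z,j)|\ge\min\{j,|\CC_z|\}$. So the two lemmas imply that, for every $\gamma<1$ and all large $n$,
\begin{align}
\P_p\big(|\CC_z|\ge n,\text{ and $z$ is not $n'$-fat for some scale }n'\ge n\big)&\le\exp(-n^\gamma),\label{e.thin}\\
\P_p\big(z\text{ is $n$-fat but not $2n$-fat}\big)&\le\exp(-n^{3A/4}).\label{e.stall}
\end{align}

\subsection{Joining fat vertices}

Let $\GG_n(v)$ be the event that the following three statements hold:
\begin{itemize}
\item[(i)] $B(v,n^2)$ contains an $n$-fat vertex;
\item[(ii)] every $n$-fat vertex of $B(v,2n^2)$ is $2n$-fat;
\item[(iii)] any two $n$-fat vertices of $B(v,2n^2)$ are at chemical distance at most $L_n$.
\end{itemize}
This event depends only on the edges inside $B(v,2L_n)$.

\begin{proposition}\label{p.good}
For all large $n$, we have $\P_p(\GG_n(v))\ge1-\exp(-n^{A/2})$.
\end{proposition}

The proof of (iii) uses the argument, from \cite{Hut23} and \cite[Section 2]{DERST26}, that a cluster is unlikely to have many edges to a cluster at a lower parameter without merging with it.

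\begin{proof}
Union bounds over one or two vertices of $B(v,2n^2)$ cost a factor of at most $\exp(Cn^2)$, which is negligible here. In particular, (ii) follows from \eqref{e.stall}.

For (i), take a maximal subset of $B(v,n^2)$ with pairwise distances larger than $2n$. By \eqref{e.growth}, it has at least $n^A$ elements. These are $n$-fat independently, each with probability at least $\theta(p)/2$ by \eqref{e.thin}. So (i) fails with probability at most $\exp(-cn^A)$.

For (iii), fix $p_c<q<q'<p$, and use the standard coupling. By (i) at parameter $q$, we may assume that some $u\in B(v,n^2)$ is $n$-fat in $\omega_q$. For fixed $z,u\in B(v,2n^2)$, let
$$\cE=\big\{z\text{ is $n$-fat in }\omega_p,\ \ u\text{ is $n$-fat in }\omega_q,\ \ d_{\omega_p}(z,u)>L_n/2\big\}.$$
It suffices to show that $\P(\cE)\le Ce^{-cM}$, where now $M=n^{A-3\kappa}$. Put
$$S=B_{\omega_p}(z,n),\qquad S'=B_{\omega_q}(u,n),\qquad U=B_{\omega_{q'}}(u,n+n^{3\kappa}),$$
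and let $I$ be the number of edges with one endpoint in $S$ and the other in $U$. On $\cE$, the set $S$ is disjoint from $U\supset S'$, and all these $I$ edges are closed in $\omega_p$.

\medskip\noindent\textbf{$I$ is unlikely to be large on $\cE$.} Condition on $\omega_{q'}$, which determines $U$, and on the restriction of $\omega_p$ to the edges not touching $U$. This determines the ball of radius $n$ around $z$ in that restriction. On $\cE$, this ball equals $S$. The edges from it to $U$ are conditionally independent, and each is open in $\omega_p$ with probability at least $\delta_1=(p-q')/(1-q')$. Hence
\begin{equation}\label{e.touch}
\P(\cE,\ I\ge j)\le(1-\delta_1)^j\qquad\text{for all } j\ge 0.
\end{equation}

\noindent\textbf{$I$ is likely to be large.} Now condition instead on $S$ and $S'$, on the states in $\omega_p$ of the edges touching $S$, and on the states in $\omega_q$ of the edges touching $S'$. Suppose that $S$ and $S'$ are disjoint and have size at least $n^A$. The labels of all other edges are still i.i.d.\ uniform. Let $\hat\omega$ agree with $\omega_{q'}$ on these other edges, and be open on the edges touching $S\cup S'$. Its conditional law dominates $\P_{q'}$.

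Apply Proposition~\ref{p.link} in $B(v,n^3)$, at parameter $q'$. With conditional probability at least $1-Ce^{-M}$, the configuration $\hat\omega$ contains $M$ edge-disjoint paths from $S$ to $S'$ of length at most $n^{3\kappa}$. Choose them as a function of $\hat\omega$, and shorten them so that they meet $S\cup S'$ only at their ends.

A path consisting of one edge contributes that edge to $I$. For every other path, the last edge does not touch $S$. So these last edges are open in $\omega_{q'}$ independently, each with conditional probability at least $\delta_2=(q'-q)/(1-q)$. When the last edge is open, the second vertex of the path is in $U$, and the first edge contributes to $I$. By the Chernoff bound,
$$\P(\cE,\ I<\delta_2M/2)\le Ce^{-cM}.$$
Together with \eqref{e.touch}, this gives the required bound on $\P(\cE)$.
\end{proof}

\section{Graphs with small F\o lner sets}\label{s.folner}

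\subsection{The distance between robust vertices}

Fix a large power of two $n_0$, and let $\NN=\{n_0,2n_0,4n_0,\dots\}$. For $s\in\NN$, a vertex is \emph{$s$-robust} if it is $n$-fat for every $n\in\NN$ with $n\ge s$.

\begin{proposition}\label{p.bulk}
Put $C_1=4(L_{n_0}+1)$. For all $s\in\NN$, all $x,y\in V$ and all $t\ge4L_s+C_1(d(x,y)+1)$,
$$\P_p\big(x\text{ and }y\text{ are $s$-robust},\ d_\omega(x,y)\ge t\big)\le e^{-t/4}.$$
\end{proposition}

\begin{proof}
Let $x=v_0,v_1,\dots,v_k=y$ be a geodesic of $G$. Let $n(i)$ be the least element of $\NN$ such that $\GG_n(v_i)$ holds for all $n\in\NN$ with $n\ge n(i)$. It is finite almost surely, by Proposition~\ref{p.good}. By (i), there is an $n(i)$-fat vertex $z_i\in B(v_i,n(i)^2)$. Repeated use of (ii) shows that $z_i$ is $n(i)$-robust.

Let $n=\max\{n(i),n(i+1)\}$. Both $z_i$ and $z_{i+1}$ are $n$-fat and lie in $B(v_i,2n^2)$, and $\GG_n(v_i)$ holds. So (iii) gives $d_\omega(z_i,z_{i+1})\le L_{n(i)}+L_{n(i+1)}$. In the same way, if $x$ and $y$ are $s$-robust, then $d_\omega(x,z_0)\le L_s+L_{n(0)}$ and $d_\omega(z_k,y)\le L_s+L_{n(k)}$. If $n(i)>n_0$, then $\GG_{n(i)/2}(v_i)$ fails. Hence, when $x$ and $y$ are $s$-robust,
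\begin{equation}\label{e.sum}
d_\omega(x,y)\le2L_s+2(k+1)L_{n_0}+2\Sigma,\qquad\text{where }\ \Sigma=\sum_{n\in\NN}\sum_{i=0}^kL_{2n}\one_{\GG_n(v_i)^c}.
\end{equation}

For each $n$, divide the indices $i$ into their residue classes modulo $5L_n$. The $v_i$ lie on a geodesic, so the events $\GG_n(v_i)$ within one class are independent. Since $A/2=10\kappa>8\kappa+1$ and $n_0$ is large,
$$\E\exp\big(5nL_nL_{2n}\one_{\GG_n(v_i)^c}\big)\le1+\exp\big(5nL_nL_{2n}-n^{A/2}\big)\le2.$$
Apply H\"older's inequality, giving each class at scale $n$ the exponent $5nL_n$. The reciprocals of the exponents add up to $\sum_{n\in\NN}1/n\le1$. We obtain
$$\E e^{\Sigma}\le\prod_{n\in\NN}2^{(k+1)/(5nL_n)}\le2^{k+1}.$$
By \eqref{e.sum} and Markov's inequality, the probability in the statement is at most
$$\exp\big(-t/2+L_s+(k+1)(L_{n_0}+1)\big)\le e^{-t/4}.\qedhere$$
\end{proof}

\subsection{Proof of Theorem~\ref{t.folner}}

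\begin{proof}
Let $x\ne y$ and $t\ge C\,d(x,y)$, with $C$ large. Let $s$ be the largest element of $\NN$ with $8L_s\le t$, so that $s\ge c\,t^{1/(4\kappa)}$. If $t\le d_\omega(x,y)<\infty$, then the common cluster of $x$ and $y$ has at least $s$ vertices. By \eqref{e.thin} and Proposition~\ref{p.bulk},
$$\P_p\big(t\le d_\omega(x,y)<\infty\big)\le2\exp(-s^{1/2})+e^{-t/4}.$$
Since $t\ge C$ is large, this is at most $\exp(-t^{1/(9\kappa)})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.fpp}]
Declare an edge open if its passage time is at most $a$, where $a$ is so large that this percolation is supercritical. There is a unique infinite cluster, by amenability \cite{BK89,LP16}. Given $\eps>0$, choose $r$ such that a ball of radius $r$ meets this cluster with probability at least $1-\eps$.

Suppose that $x'\in B(x,r)$ and $y'\in B(y,r)$ belong to the infinite cluster. Then $T(x,y)$ is at most $a\,d_\omega(x',y')$ plus the total passage time of the edges in the two balls. The latter is a tight family of random variables. By Theorem~\ref{t.folner} and a union bound over the $\vol(r)^2$ possible pairs, we have $d_\omega(x',y')\le C(d(x,y)+2r)$ outside an event whose probability tends to $0$. Therefore
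$$\limsup_{d(x,y)\to\infty}\P\big(T(x,y)>(aC+1)\,d(x,y)\big)\le2\eps.$$
The constant $aC+1$ does not depend on $\eps$, so the claim follows.
\end{proof}

\section{The exponential tail}\label{s.exp}

It remains to show that a long open geodesic is exponentially unlikely to avoid all robust vertices. Such a geodesic may pass through many pockets packed next to each other. They share closed edges, so they are not independent, and we need a joint bound.

\subsection{Many pockets at once}

\begin{lemma}\label{l.joint}
If $n_0$ is large enough, there is $c_1>0$ with the following property. Let $z_1,\dots,z_w\in V$ and $n_1,\dots,n_w\in\NN$, and put $\sigma=\sum_in_i^{A/2}$. Let $\cB$ be the event that there are pairwise disjoint $\eta$-pockets $P_i\subset B(z_i,2n_i)$ with $n_i^A\le|P_i|\le(2n_i)^A$. Then $\P_p(\cB)\le2e^{-c_1\sigma}$.
\end{lemma}

\begin{proof}
Let $\cE_i$ be the event that $B(z_i,2n_i)$ contains an $\eta/2$-pocket of size at least $n_i^{A/4}/4$. By Lemma~\ref{l.pocket},
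$$\P_p(\cE_i)\le\vol(2n_i)\exp(-n_i^{A/8}/2)\le1/4.$$
So, by Markov's inequality, the event $\cA=\{\sum_in_i^{A/2}\one_{\cE_i}\le\sigma/2\}$ has probability at least $1/2$.

Let $\omega\in\cB$, with pockets $P_i$. Suppose that $\omega'$ differs from $\omega$ on at most $n_i^{3A/4}$ of the edges touching $P_i$. We claim that $\omega'\in\cE_i$. Put $b=|P_i|\ge n_i^A$. The graph induced by $\omega'$ on $P_i$ has at most $2b^{3/4}$ components. Hence the components of size at least $b^{1/4}/4$ cover at least half of $P_i$. Their open boundaries in $\omega'$ are disjoint subsets of $\partial P_i$, of total size at most $b^{1-\eta}+b^{3/4}\le2b^{1-\eta}$. So one of these components, say $Q$, satisfies
$$|\partial_{\omega'}Q|\le4b^{-\eta}|Q|\le b^{-\eta/2}|Q|\le|Q|^{1-\eta/2}.$$
This proves the claim.

Now let $\alpha_e$ be the sum of $n_i^{-A/4}$ over the indices $i$ for which $e$ touches $P_i$. An edge touches at most two of the pockets, so
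$$\|\alpha\|_2^2\le2\sum_i\Delta|P_i|\,n_i^{-A/2}\le2^{A+1}\Delta\sigma.$$
By the claim, every $\omega'\in\cA$ satisfies
$$\sum_{e:\,\omega_e\ne\omega'_e}\alpha_e\ge\sum_{i:\,\omega'\notin\cE_i}n_i^{A/2}\ge\sigma/2.$$
The lemma follows from \eqref{e.tal}, with $c_1=1/(2^{A+5}\Delta)$.
\end{proof}

\subsection{Geodesics without robust vertices}

\begin{lemma}\label{l.end}
Assume \eqref{e.G}. There are $s\in\NN$ and $c,C>0$ such that, for all integers $t\ge s$,
$$\P_p\big(\text{some geodesic of $\omega$ of length $t$ starts at $x$ and has no $s$-robust vertex}\big)\le Ce^{-ct}.$$
\end{lemma}

\begin{proof}
Fix $\gamma\in(\beta,1)$, and let $s$ be large. Suppose that $\Gamma$ is such a geodesic. Let $X\ni x$ be a maximal set of vertices of $\Gamma$ whose pairwise distances in $G$ are larger than $2s$, and put $b=|X|$. Every vertex of $\Gamma$ is within distance $2s$ of $X$. Hence $b\ge t/\vol(2s)$, and $X$ is connected in the graph that joins vertices at distance at most $5s$. There are at most $(e\vol(5s))^b$ such connected sets of size $b$ containing $x$. We bound the probability that a fixed set $X$ arises in this way.

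\medskip\noindent\textbf{Case 1: at least half of the vertices of $X$ are not $s$-fat.} Each of these vertices $z$ lies on $\Gamma$, so $|B_\omega(z,s)|\ge s$. The events
$$\{|B_\omega(z,s)|\ge s,\ z\text{ is not $s$-fat}\},\qquad z\in X,$$
are independent, and each has probability at most $\exp(-s^\gamma)$ by \eqref{e.thin}. So this case has probability at most $2^b\exp(-bs^\gamma/2)$.

\medskip\noindent\textbf{Case 2: at least half of the vertices of $X$ are $s$-fat.} None of them is $s$-robust. So for each such $z$ there is a scale $n_z\ge s$ for which $z$ is $n_z$-fat but not $2n_z$-fat. By Lemma~\ref{l.fat}, there is an $\eta$-pocket $P_z=B_\omega(z,j)$ with $n_z\le j<2n_z$. It satisfies $n_z^A\le|P_z|\le(2n_z)^A$.

Go through these vertices in decreasing order of $n_z$, and select a vertex if its pocket is disjoint from those already selected. Let $X'$ be the selected set. Each $s$-fat vertex of $X$ is within chemical distance $4n_z$ of some $z\in X'$. Since $\Gamma$ is a geodesic of $\omega$, at most $9n_z$ of its vertices are that close to $z$. Therefore $\sum_{z\in X'}n_z\ge b/18$, and so
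$$\sum_{z\in X'}n_z^{A/2}\ge\frac{s^{A/2-1}\,b}{36}+\frac12\sum_{z\in X'}n_z^{A/2}.$$
Apply Lemma~\ref{l.joint}, and sum over the choices of $X'$ and of the scales $n_z$. This case has probability at most
$$2\exp\Big(-\frac{c_1s^{A/2-1}b}{36}\Big)\Big(1+\sum_{n\in\NN,\ n\ge s}e^{-c_1n^{A/2}/2}\Big)^b\le2^{b+1}\exp\Big(-\frac{c_1s^{A/2-1}b}{36}\Big).$$

For large $s$, the two cases together have probability at most $\exp(-bs^\gamma/3)$. On the other hand, $\log\vol(5s)\le(5s)^\beta$ by \eqref{e.G}, and $\beta<\gamma$. So we can fix $s$ such that the sum over all $X$ of size $b$ is at most $e^{-b}$. Summing over $b\ge t/\vol(2s)$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{t.main}}

\begin{proof}
Let $s$ be given by Lemma~\ref{l.end}, and put $\eps=1/(8C_1)$. Let $x\ne y$ and $t\ge C\,d(x,y)$, with $C$ large. On the event $\{t\le d_\omega(x,y)<\infty\}$, take a geodesic of $\omega$ from $x$ to $y$. Apply Lemma~\ref{l.end} to its first $\lfloor\eps t\rfloor$ steps and to its last $\lfloor\eps t\rfloor$ steps. Outside an event of probability $O(e^{-ct})$, we find $s$-robust vertices $z\in B(x,\eps t)$ and $z'\in B(y,\eps t)$ with $d_\omega(z,z')\ge t/2$.

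For any $z,z'$ in these two balls,
$$4L_s+C_1(d(z,z')+1)\le4L_s+C_1(d(x,y)+1)+t/4\le t/2.$$
So Proposition~\ref{p.bulk} and a union bound give
$$\P_p\big(t\le d_\omega(x,y)<\infty\big)\le O(e^{-ct})+\vol(\eps t)^2e^{-t/8}.$$
By \eqref{e.G}, and since $t\ge C$ is large, this is at most $e^{-c't}$ for some $c'>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.growth}]
The upper bound is trivial. Let $\CC_\infty$ be the unique infinite cluster. For distant $x$ and $y$, replace the events $\{x\in\CC_\infty\}$ and $\{y\in\CC_\infty\}$ by the independent events that $\CC_x$ and $\CC_y$ leave the balls of radius $d(x,y)/3$ around $x$ and $y$. By \eqref{e.radius}, this shows that the original events have covariance at most $Ce^{-c\,d(x,y)}$. This bound is summable in $y$, by \eqref{e.G}. Hence the variance of $|\CC_\infty\cap B(o,R)|$ is at most $C\vol(R)$.

By Chebyshev's inequality and the Borel--Cantelli lemma, almost surely
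$$|\CC_\infty\cap B(o,2^j)|\ge\theta(p)\vol(2^j)/2\qquad\text{for all large } j.$$
By Theorem~\ref{t.main}, \eqref{e.G} and the Borel--Cantelli lemma, we also have $\CC_o\cap B(o,2^j)\subset B_\omega(o,C2^j)$ for all large $j$, almost surely. On the event $\{o\in\CC_\infty\}$, the lower bound follows by taking the largest $j$ with $C2^j\le r$.
\end{proof}

\end{document}
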